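# Compact hyperbolic Coxeter polytopes have dimension at most 15

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\mathbb H^n$ contains no compact Coxeter polytope when $n\ge16$. The best previous bound was $n\le17$, and $n\le15$ was known only for arithmetic polytopes. We study the Lannér diagrams around one vertex. This vertex maximises the distance from a base point after a penalty for long chains in its Coxeter diagram.

## 1. Introduction

A Coxeter polytope is a convex polytope whose dihedral angles are submultiples of $\pi$. Compact ones in $\mathbb H^n$ are known for $n\le8$ (Bugaenko [Bu]). Vinberg [V1] proved in 1984 that $n\le29$. Recently Kolpakov [Ko] obtained $n\le17$, and $n\le15$ for arithmetic polytopes, using Vinberg's bound and linear programming certificates.

**Theorem.** *Every compact Coxeter polytope in $\mathbb H^n$ has $n\le15$. Equivalently, there is no cocompact discrete reflection group in $\mathbb H^n$ for $n\ge16$.*

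The proof uses neither earlier bound. The exact maximal dimension remains open, and lies between 8 and 15.

We use the idea behind Tumarkin's classification of polytopes with $n+3$ facets [Tu], which builds on [V1] and [Es]. Missing faces are Lannér diagrams, and any $n+2$ facets have zero Gram determinant. We apply this near a single vertex of a polytope with any number of facets.

The choice of a vertex farthest from a base point appears in [Ko], and extremal faces go back to Nikulin [Ni]. As in [Ko], one obtains a vector of norm less than 1 and bounds its projections onto the components of the vertex diagram from below. Long components of type $A$, $B$ or $D$ give weak bounds, because their edges point in nearly the same direction. The new ingredient is a penalty on such components. It strengthens the inequalities for the edges that break a long chain.

All numerical bounds below are evaluations of the displayed formulas.

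## 2. The edges at a vertex

Let $P\subset\mathbb H^n\subset\mathbb R^{n,1}$ be a compact Coxeter polytope. Identify facets with their inward unit normals and put $c(e,e')=-(e,e')$. For distinct facets this is $\cos(\pi/m)$ or exceeds 1, so it is either $0$ or at least $1/2$.

We call the edges of the Coxeter diagram *bonds*. A bond is *simple* if its label is 3, and *heavy* if it is dotted or has label at least 5. A diagram without heavy bonds is *light*. Put $\eta=\cos(\pi/5)=0.80901\ldots$

We use the following standard facts ([V2], [Tu, §2]). The polytope $P$ is simple, and its vertices correspond to the elliptic subdiagrams with $n$ nodes. There are no parabolic subdiagrams, and every non-elliptic subdiagram contains a Lannér diagram. The Lannér diagrams [La] are:

- a dotted bond, and the triangle diagrams $(p,q,r)$ with $1/p+1/q+1/r<1$;
- $[3,5,3]$, $[5,3,4]$, $[5,3,5]$, $[5,3^{1,1}]$, $[5,3,3,3]$, $[5,3,3,4]$, $[5,3,3,5]$, $[5,3,3^{1,1}]$;
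- the cycles $(4,3,3,3)$, $(5,3,3,3)$, $(4,3,4,3)$, $(5,3,4,3)$, $(5,3,5,3)$, $(4,3,3,3,3)$.

Each is a cycle or a tree, and each tree has a heavy bond.

For an elliptic diagram $E$, let $W^E$ be its inverse Gram matrix and put $a(s,E)^2=W^E_{ss}$. The entries of $W^E$ are nonnegative and do not decrease when $E$ is enlarged. With the usual numbering $s_1,\dots,s_k$, the value of $a(s_i)^2$ is:

- $2i(k+1-i)/(k+1)$ in $A_k$;
- $2i$ in $B_k$ for $i<k$, and $k$ for $i=k$;
- $2i$ in $D_k$ for $i\le k-2$, and $k/2$ for the last two nodes.

Fix a vertex $v$ with diagram $S$, and let $(\omega_s)$ be the basis of $v^\perp$ dual to $S$. A facet $u\notin S$ has the form $u=-\lambda_u-t_uv$, where $\lambda_u=\sum_s c(u,s)\omega_s$ and $t_u>0$. Hence, for distinct $u,w\notin S$,
$$t_u^2=|\lambda_u|^2-1,\qquad t_ut_w=(\lambda_u,\lambda_w)+c(u,w).\tag{1}$$
In the language of [Tu], $-t_u^2$ is the local determinant of $S+u$ at $u$. The second identity expresses $\det(S+u+w)=0$.

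For $s\in S$ put $T=S-s$. The *edge of $s$* leaves $v$ in the direction $\hat\omega_s=\omega_s/|\omega_s|$. It ends on the unique facet $u=u_s\notin S$ for which $S'=T+u$ is elliptic. Let $\ell$ be its length, and put
$$\gamma=c(u,s)+\sum_{r,r'\in T}c(u,r)W^T_{rr'}c(r',s),\qquad \sigma=\sum_{r,r'\in T}c(u,r)W^T_{rr'}c(r',u),$$
$$a=a(s,S),\qquad b=a(u,S')=(1-\sigma)^{-1/2},\qquad\beta=\gamma b.$$
The part of $\lambda_u$ orthogonal to $T$ is $\gamma\omega_s$, so $t_u^2=\gamma^2a^2-b^{-2}$. Therefore
$$\tanh\ell=t_u/(\lambda_u,\hat\omega_s),\qquad\cosh\ell=\gamma ab=\beta a,\qquad\sinh\ell=t_ub.\tag{2}$$

We write $C$ for the component of $s$ in $S$, and $K$ for the component of $u$ in $S'$. We write $L$ for a Lannér subdiagram of $S+u$; it contains $s$ and $u$. Computing $\gamma,a,b$ inside $L$ gives lower bounds for them, and the product of these lower bounds exceeds 1.

**Lemma 1.** *If $u_s\ne u_{s'}$, then $\tanh\ell_s\tanh\ell_{s'}\ge r:=(\hat\omega_s,\hat\omega_{s'})$.*

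*Proof.* Write $u=u_s$ and $w=u_{s'}$. Let $\lambda,\lambda'$ be the projections of $\lambda_u,\lambda_w$ to the plane spanned by $\omega_s,\omega_{s'}$. Since $W^{S-s-s'}\ge0$, both are nonnegative combinations of $\hat\omega_s,\hat\omega_{s'}$, and $(\lambda_u,\lambda_w)\ge(\lambda,\lambda')$. The bilinear inequality $(\lambda,\lambda')\ge r(\lambda,\hat\omega_s)(\lambda',\hat\omega_{s'})$ holds on the four pairs of generators, hence in general. Now use (1) and (2). ∎

## 3. The penalised farthest vertex

Define $\Pi$ on elliptic diagrams multiplicatively over components, by
$$\Pi(A_k)=\Big(\frac{2^{(k+1)/2}}{k+1}\Big)^{1/3}\ (k\ge3),\qquad \Pi(B_k)=\Pi(D_k)=\begin{cases}1.041,&k=4,\\2^{(k-4)/6},&k\ge5,\end{cases}$$
and $\Pi=1$ on all other connected diagrams. Thus $\Pi(A_3)=1$ and $\Pi(A_4)=1.0420\ldots$

Fix $x\in P$. **From now on $v$ is a vertex maximising $\cosh d(x,v)/\Pi(S)$.** Write $x=\cosh d(x,v)\,(v+\xi)$ with $\xi\in v^\perp$. Then $|\xi|<1$, and $(\xi,s)\ge0$ for $s\in S$. For a union $U$ of components of $S$, let $\mu(U)$ be the squared norm of the projection of $\xi$ to its span. Summing over components,
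$$\sum_C\mu(C)<1.\tag{3}$$

Put $X=X_s=(\xi,\hat\omega_s)$, so that $\mu(C)\ge X^2$. Also put
$$R=R_s=\frac{\Pi(T)}{\Pi(S)},\qquad\rho=\frac{\Pi(S')}{\Pi(T)},\qquad f(c,R)=\frac{c-R}{\sqrt{c^2-1}}.$$
Comparing $v$ with the other end of the edge gives $\cosh\ell-X\sinh\ell\le\rho R$, that is,
$$X\ge f(\cosh\ell,\rho R).\tag{4}$$
The function $f$ decreases in $R$, and increases in $c$ when $cR\ge1$.

We sometimes combine two edges of $C$ whose directions have cosine $r$. If $X_s\ge y\ge ry'$ and $X_{s'}\ge y'\ge ry$, then
$$\mu(C)\ge(y^2+y'^2-2ryy')/(1-r^2).\tag{5}$$

Call an edge *plain* unless $K$ has type $A$, $B$ or $D$ and rank at least 4. A non-plain edge is a *tip* edge if $b^2\le2$, and an *inner* edge otherwise. For a tip edge, $u$ has exactly one neighbour $r$ in $S'$, the bond $ur$ is simple, and $a(r,T)^2\le2$.

Call the diagrams $A_k$ $(k\ge8)$ and $B_k,D_k$ $(k\ge5)$ *large*.

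**Lemma 2.**

1. *For a plain edge, $\rho\le1$.*
2. *For a tip edge, $\rho^3\le b^2/\sqrt2$, so $\rho\le1.1225$. Moreover $\rho\le1.08$ unless $K-u$ is large.*
3. *For an inner edge, $\rho^3\le b^2/2$. If $u$ is the branch node of $D_k$ or one of the last three nodes of $B_k$, then $\rho^3\le b^2/3.545$. For the second last node of $B_k$, $\rho^3\le b^2/5.3$.*

*Proof.* Part 1 follows from $\Pi(K)=1$ and $\Pi\ge1$. For the rest, note that $\Pi(A_{j-1})^3\ge2^{j/2}/j$ for all $j\ge2$.

In $A_k$ this gives $\rho^3\le j(k+1-j)/(k+1)$ at an interior node $s_j$. At an end, $\rho^3=\sqrt2\,k/(k+1)$.

In $B_k$ or $D_k$ with $k\ge5$, it gives $\rho^3\le\sqrt2$ at $s_1$ and $\rho^3\le j$ at $s_j$ for $2\le j\le k-3$. It gives $\rho^3\le(k-2)/2$ at $s_{k-2}$, and $\rho^3\le(k-1)/2^{3/2}$ at $s_{k-1}\in B_k$. At a last node $\rho^3=k/4$.

In $B_4$ and $D_4$ we have $\rho=1.041$. Finally, $\Pi(A_8)/\Pi(A_7)$ and $\Pi(B_5)/\Pi(B_4)$ are below 1.08. ∎

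For a plain edge with $R\le1$, inequality (4) gives
$$X^2\ge(\cosh\ell-1)/(\cosh\ell+1).\tag{6}$$

For the other edges we use the tangent line bounds
$$(b^2/\sqrt2)^{1/3}\le0.375+0.53b,\qquad (b^2/2)^{1/3}\le0.3543+0.4573b.$$
If $A\cosh\ell-B\le X\sinh\ell$ with $A>B\ge0$, then $X\ge\sqrt{A^2-B^2}$. So for $0<\kappa\le\gamma a$ we obtain
$$\begin{aligned}X^2&\ge\Phi(\kappa,R):=(1-0.53R/\kappa)^2-(0.375R)^2&&\text{(non-plain edges)},\\X^2&\ge\Psi(\kappa,R):=(1-0.4573R/\kappa)^2-(0.3543R)^2&&\text{(inner edges)}.\end{aligned}\tag{7}$$
In every application $A>B$, and hence $X>0$. We omit the argument $R$ when it equals 1.

## 4. Edges of light components

Call $s$ *ordinary* if $C$ is light and all bonds of $C$ at $s$ are simple.

**Lemma 3.** *Let $C$ be light and let the edge of $s$ be non-plain. Then $\gamma\ge\eta$, unless $L$ is a light cycle of length 4 (where $\gamma\ge0.60$) or length 5 (where $\gamma\ge0.48$).*

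*Put $\tilde b=\beta/\eta$. If $s$ is ordinary, then $\rho^3\le\tilde b^2/\sqrt2$, so $X^2\ge\Phi(\eta a,R)$. If $C$ is simply laced and the edge is inner, then $\rho^3\le\tilde b^2/2$, so $X^2\ge\Psi(\eta a,R)$.*

*Proof.* Every bond of $L$ other than $su$ lies in $C$ or $K$. So either $su$ is heavy or $L$ is a light cycle. Triangles have $\gamma\ge0.85$, and the bounds for longer cycles follow from the formula for $\gamma$. If $\gamma\ge\eta$, then $\tilde b\ge b$ and Lemma 2 applies.

Suppose $s$ is ordinary and $\gamma<\eta$. A bond $su$ of label 4 would give $\gamma\ge0.83$. So $L-s$ is $B_3$ or $B_4$, and $K$ has type $B$. According to the position of $u$ in $L-s$, the value of $\gamma$ is at least
$$0.85,\ 0.60,\ 0.73\quad(B_3),\qquad 0.85,\ 0.60,\ 0.52,\ 0.67\quad(B_4).$$
Lemma 2(3) now gives $\rho^3\le\tilde b^2/2$, except at the second node of $B_4$. There it gives $\rho^3\le\tilde b^2/1.9$, and $C$ is not simply laced. ∎

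The function $c\mapsto f(c,Ac^{2/3})$ increases wherever $Ac^{2/3}\ge3/\sqrt8$. Hence, if $C$ is simply laced, $R\ge0.9$ and $B\ge2$, then for an edge of any kind
$$\cosh\ell\ge B\eta a\ \Longrightarrow\ X\ge f\big(B\eta a,\,(B^2/2)^{1/3}R\big).\tag{8}$$

Say that $u$ has *type I at $z$* if $\lambda_u=\eta\omega_z$. Say that it has *type II at $z$* if $\lambda_u=\frac12\omega_z+\eta\omega_{s_0}$ for an isolated node $s_0$ of $S$.

**Lemma 4.** *Let $C$ be light, and let $s$ lie on a simple bond of $C$.*

1. *If $L$ is a cycle, then $\beta\ge0.75$. Moreover $\beta\ge0.85$ if $|L|\le4$, and $\beta\ge1.05$ if $s$ is ordinary.*
2. *If $L$ is a tree and $\beta<0.9$, then $u$ has type I or II at a node $z$. Either $z=s$, or $z$ is a leaf of $C$ joined to $s$ by an unbranched path of at most two simple bonds. We have $\beta\ge\eta$, except for type I with $z\ne s$, where $\beta\ge0.688$.*

*Proof.* 1. By monotonicity it suffices to compute $\beta$ in $(3,3,4)$, $(4,3,3,3)$ and $(4,3,3,3,3)$. The minima exceed $0.98$, $0.85$ and $0.75$ respectively. For ordinary $s$ they exceed $1.10$, $1.07$ and $1.05$.

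2. Let $z$ follow $u$ on the path in $L$ from $u$ to $s$, and let $d$ be the distance from $z$ to $s$. Let $\sigma_0$ be the contribution to $\sigma$ of the components of $T$ not containing $z$. Put $g=c(u,z)^2/(1-\sigma_0)$. Comparing the path with $A_d$ gives
$$\beta^2\ge\frac{g}{(d+1)(d+1-2dg)}.\tag{9}$$

Either $uz$ is heavy, or a heavy bond of $L$ lies in another branch at $u$, in which case $\sigma_0\ge\eta^2$. So $g\ge0.81$, which gives $\beta\ge0.9$, except in three cases.

- The bond $uz$ has label 6 and $\sigma_0=0$. Since $\widetilde G_2$ is excluded, $d=1$ and $zs$ has label 4. Then $\beta>1$.
- Type I. For $d=0,1,2,3$, formula (9) gives $\beta\ge\eta,\ 0.688,\ 0.755,\ 1.49$.
- Type II. For $d=0,1,2$, it gives $\beta\ge0.85,\ \eta,\ 1.51$.

Suppose $d\ge1$. If the path contains a bond of label 4, then $\beta\ge0.97$. If the component of $z$ in $T$ has more than $d$ nodes, then $\beta\ge1.51$. ∎

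Call an edge *long* if it is plain and $\beta\ge1.49$.

## 5. Components of rank at least 5

For $E_6,E_7,E_8$ use the branch node, where $a^2=12,24,60$ and $R=1,1,\Pi(A_4)$. Lemma 4 gives $\beta\ge0.688$. By (4) and Lemma 3,
$$\mu(E_6)\ge0.408,\qquad\mu(E_7)\ge0.54,\qquad\mu(E_8)\ge0.66.\tag{10}$$

Now let $C$ have type $A_k$, $B_k$ or $D_k$ with $k\ge5$. Put $y_0=0$ and $y_i=(\xi,\omega_{s_i})=a_iX_i$. Define
$$e=\sum_{i=1}^{M}(y_i-y_{i-1})^2,\quad M=\lfloor(k+1)/2\rfloor\qquad\text{for }A_k,$$
$$e=\tfrac12\sum_{i=1}^{M}(y_i-y_{i-1})^2,\quad M=k-2\qquad\text{for }B_k,D_k.$$
The numbers $(y_i-y_{i-1})/\sqrt2$ are standard orthonormal coordinates of the projection of $\xi$. So $\mu(C)\ge e$ for $B_k$ and $D_k$. For $A_k$, $\mu(C)$ is at least the mean of the two values of $e$ obtained by numbering from either end.

Put
$$Y_2=a_2f(0.9a_2,R_2),\qquad Y_i=a_if(\eta a_i,R_i)\ \ (3\le i\le M),\qquad Z_j=a_jf(1.49a_j,R_j).$$
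Under lower bounds on the $y_i$, the sum $e$ is minimised by their least nondecreasing concave majorant vanishing at 0. The table gives lower bounds for this minimum under three sets of constraints:

- $e_0$: $y_i\ge Y_i$ for $2\le i\le M$;
- $e_1$: $y_j\ge Z_j$ for some $j\in\{1,2\}$, and $y_i\ge Y_i$ for $3\le i\le M$;
- $e_2$: $y_j\ge Z_j$ for some $j\in\{3,4\}$ with $j\le M$, and $y_i\ge Y_i$ for $j<i\le M$.

| $k$ | $A$: $e_0$ | $A$: $e_1$ | $A$: $e_2$ | $B,D$: $e_0$ | $B,D$: $e_1$ | $B,D$: $e_2$ |
|---|---|---|---|---|---|---|
| 5 | .361 | .57 | .49 | .428 | .51 | .61 |
| 6 | .454 | .64 | .62 | .565 | .64 | .66 |
| 7 | .541 | .73 | .60 | .661 | .72 | .73 |
| 8 | .617 | .80 | .70 | .730 | .79 | .78 |
| 9 | .685 | .86 | .78 | .786 | .85 | .83 |
| 10 | .746 | .91 | .85 | .832 | .89 | .86 |
| 11 | .801 | .96 | .90 | .870 | .93 | .90 |
| 12 | .851 | 1.01 | .95 | .904 | .96 | .93 |
| 13 | .898 | 1.05 | .99 | .934 | .99 | .96 |
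| 14 | .941 | 1.09 | 1.03 | .960 | 1.02 | .99 |
| 15 | .981 | 1.09 | 1.03 | .984 | 1.02 | 1.01 |
| 16 | 1.018 | 1.09 | 1.03 | 1.006 | 1.02 | 1.01 |

For example, for $A_{16}$ the values $Y_2,\dots,Y_8$ are approximately
$$1.190,\ 1.553,\ 1.872,\ 2.084,\ 2.232,\ 2.325,\ 2.371.$$
For $B_{16}$ and $D_{16}$ the values $Y_i/\sqrt2$ are approximately
$$0.951,\ 1.290,\ 1.611,\ 1.874,\ 2.107,\ 2.319,\ 2.514,\ 2.697,\ 2.868,\ 3.031,\ 3.169,\ 3.286,\ 3.378.$$

**Proposition 5.** *We have $k\le15$ and $\mu(C)\ge e_0$. If the edge of $s_1$ or $s_2$ is long, then $\mu(C)\ge(e_0+e_1)/2$ in type $A$, and $\mu(C)\ge e_1$ in types $B,D$. If the edge of $s_3$ is long, the same holds with $e_2$ in place of $e_1$.*

*Proof.* First let $k\le16$. The nodes $s_i$ with $2\le i\le M$ are ordinary. Evaluation shows that $\Phi(\eta a_i,R_i)\ge(Y_i/a_i)^2$ in each case, so a non-plain edge gives $y_i\ge Y_i$. By Lemma 4 a plain edge does too, except in the following situations.

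(a) *A facet has type I at one of the last two nodes of $D_k$, and $i=k-2$.* The edge of $s_{k-3}$ ends on this facet, with $K=H_4$ and $\beta\ge2.99$. Since $(\xi,s)\ge0$ for all $s\in S$,
$$y_{k-2}\ge y_{k-3}\ge a_{k-3}-R_{k-3}/2.99>Y_{k-2}.$$
So the bound holds anyway.

(b) *A facet has type II at $s_1$, or type I or II at $s_2$, and $i=2$.* The edge of $s_3$ ends on this facet, with $K=H_3$ or $H_4$, and it is long. So $e\ge e_2$.

(c) *A facet has type I at $s_1$, and $i\in\{2,3\}$.* The edges of $s_1,s_2,s_3$ end on this facet and are not long. Unless $C=D_5$, the edge of $s_4$ also ends on it, and is long. So $e\ge e_2$ if $M\ge4$.

When (c) occurs with $M=3$, we argue directly. For $A_5,A_6,B_5$ we have $X_4^2\ge0.47,\ 0.549,\ 0.65$ respectively. This implies all the claims, whichever end of $A_k$ is involved.

For $D_5$, the edge of $s_3$ has $\cosh^2\ell=3.427\ldots$, and the edges of $s_4,s_5$ end on other facets. Lemma 1 gives $\cosh\ell\ge2\eta a$ for both of them, so $X\ge0.589$ by (8). Their directions have cosine $3/5$, so $\mu\ge0.433$ by (5).

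Since $e_2\ge e_0$, the stated bounds follow. For $k>16$ the constraints for $k=16$ remain valid, because $a_i$ and $1/R_i$ do not decrease with $k$. Thus $k\ge16$ would give $\mu(C)>1$, contradicting (3). ∎

## 6. Components of rank at most 4

Set
$$(q,\varepsilon)=\begin{cases}(1.08,\ 1/16)&\text{if $S$ has no large component},\\(1.1225,\ 0.0545)&\text{otherwise}.\end{cases}$$
If $|C|\le4$, then $R=1/\Pi(C)\le1$, and every tip edge of $C$ has $\rho\le q$.

Two configurations need separate treatment.

A facet $u=u_s$ is *exceptional* if $L-u$ is a union of components of $S$ containing all neighbours of $u$ in $S$, and $L$ is either $(2,3,7)$ or a dotted bond with $t_u^2\le1/3$. The components of $L-u$ are then also called exceptional.

A component $C$ is a *parasite* if, for a facet $u=u_s$ with $s\in C$, both of the following hold.

- (P1) Either $C=A_1$ and the bond $su$ has a finite label $m\ge5$, or $C=H_2$ and $C+u=H_3$, or $C=H_3$ and $C+u=H_4$.
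- (P2) The node $u$ has exactly one neighbour $r$ in $S-C$, the bond $ur$ is simple, and $a(r,S)^2\le2$.

The component of $r$ is the *host* of $C$. If (P1) holds and (P2) fails, then $S-C$ contributes at least $1/2$ to $\sigma$.

**Proposition 6.** *A component of rank at most 4 that is neither exceptional nor a parasite satisfies the following bounds. In particular $\mu(C)\ge\varepsilon|C|$.*

| $C$ | $A_1$ | $A_2$ | other rank 2 | $A_3$ | other rank 3 | $A_4$ | other rank 4 |
|---|---|---|---|---|---|---|---|
| $q=1.08$ | .063 | .134 | .125 | .188 | .218 | .290 | .267 |
| $q=1.1225$ | .063 | .113 | .125 | .164 | .218 | .257 | .267 |

*Proof.* We use (6) for plain edges and (7) for the others.

**Type $A_1$.** Suppose $su$ is dotted. Then $b^2\ge4/3$ or $t_u^2>1/3$, so $\cosh^2\ell>4/3$. A plain edge gives $0.071$, and a non-plain edge gives $\Phi(1)>0.08$.

Suppose $su$ has label at least 5. Then $b^2\ge2$ and the edge is not a tip edge. It gives $0.067$ or $\Psi(\eta)>0.063$.

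Otherwise $L$ is a tree with a heavy bond in $L-s$. The edge is plain, and Lannér's list gives $\cosh\ell\ge1.15$.

**Rank 2, label $m\ge4$.** Suppose some choice of $s$ and $L$ has $L\cap C=\{s\}$. Then $\cosh\ell>a\ge\sqrt2$, and $su$ is heavy if the edge is non-plain. We get $0.17$ or $\Phi(\eta\sqrt2)>0.147$.

Otherwise both edges end on the same facet $u$. Write $C=\{s,z\}$ with $c(u,z)\ge c(u,s)$, and use the edge of $s$.

- If $C+u$ is a Lannér diagram, then $\cosh\ell\ge1.376$. For $(2,3,7)$ this uses $b^2\ge2$, which holds because $u$ is not exceptional. A non-plain edge is inner with $\gamma a\ge0.97$. In both cases $X^2>0.15$.
- If $C+u=B_3$, then $L$ has a heavy bond in $K$. The edge is plain and $\cosh\ell\ge1.618$.
- If $C+u=H_3$, then $\gamma a=0.68819\ldots$ and $b^2\ge4$. A plain edge gives $0.158$. If the edge is non-plain, then $u$ is the branch node of some $D_k$, since (P2) fails. For $b^2=4$ we get $X\ge f(1.3763,1.041)>0.354$. For $b^2\ge6$, Lemma 2(3) gives $X>0.36$.

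**Types $H_4$ and $H_3$.** Number the nodes along the path so that $s_1s_2$ has label 5, and take $s=s_1$.

For $H_4$ we have $\gamma a\ge1.497$, and either $b^2\ge8/5$ or $\gamma\ge1/2$. So $\cosh\ell\ge1.89$. We get $0.30$ or $\Phi(1.497)>0.276$.

For $H_3$, first let $u$ be joined to $s_1$ or $s_2$. Then $\gamma a\ge1.4$, and $\Phi(1.4)>0.24$. Also $\cosh\ell\ge1.618$ unless $\lambda_u=\frac12\omega_{s_1}$. In that case the edge of $s_3$ is plain with $\cosh\ell>2.1$.

Now let $s_3$ be the only neighbour of $u$ in $C$. If the label is at least 4, the edge is plain with $\cosh\ell\ge1.851$. If the label is 3, then (P2) fails, so $b^2\ge6$ and again $\cosh\ell\ge1.851$. A non-plain edge then has $K=B_4$ or $D_5$. So $X\ge f(1.851,1.1225)>0.467$.

**Types $F_4,B_3,B_4,D_4$.** For $F_4$ take a node with $a^2=12$. Lemmas 3 and 4 give $\cosh\ell\ge2.38$, and $\gamma a\ge1.66$ if the edge is non-plain. So $X^2>0.32$.

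For the other three types take $s=s_2$, where $a=2$. A non-plain edge gives $\Phi(2\eta)>0.31$, unless $C=B_3$ and $L$ is a 4-cycle. In that case the edge is inner and gives $\Psi(1.2)>0.25$.

A plain edge with $\beta\ge\eta$ gives $X^2\ge f(2\eta,R)^2$. This exceeds $0.236$ for $B_3$, and $0.267$ for $B_4$ and $D_4$. By Lemma 4, the remaining case is type I at a leaf adjacent to $s$. Then $C+u$ is a Lannér diagram, and the edge of another leaf of $C$ is plain with $\cosh\ell\ge1.851$.

**Types $A_2,A_3,A_4$.** Call a node *central* unless it is an end of $A_3$ or $A_4$. By Lemma 3, an inner edge at a central node gives $X^2\ge0.134,\ 0.234,\ 0.306$ respectively. Assume there is no such edge.

Suppose one facet ends both edges of $A_2$, all three edges of $A_3$, or both central edges of $A_4$. Then $L$ contains the corresponding nodes. We find a plain edge with $\cosh\ell\ge1.39,\ 1.70,\ 1.86$ respectively, which suffices.

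- If $L$ is a tree, take the one of these nodes farthest from $u$ and use the proof of Lemma 4. For $A_2$, Lannér's list gives $g\ge\cos^2(\pi/8)$, since $(2,3,7)$ would be exceptional. For type I at an end of $A_4$, take the opposite end instead.
- If $L$ is a triangle, take a node of $C$ opposite a bond of label at least 4. If $L$ is a longer cycle, take an interior node of the path $L-u$. In both cases $\beta\ge1.207$ and the edge is not a tip edge.

Otherwise choose adjacent nodes $s,s'$ with $u_s\ne u_{s'}$, both central if $C=A_4$. Their cosine is $r=1/2,\ 1/\sqrt3,\ 2/3$ respectively.

Suppose neither edge is inner, and put $Q=q/\Pi(C)$. Regard $f(c,Q)$, with $c=\cosh\ell$, as a function of $\log\tanh\ell$. It is increasing, with second derivative $(Qc(c^2-2)+1)/\tanh\ell$. So it is convex for $\tanh\ell\ge1/2$. Lemma 1 therefore gives
$$X_s+X_{s'}\ge\frac{2(1-Q\sqrt{1-r})}{\sqrt r},\qquad\mu(C)\ge\frac{(X_s+X_{s'})^2}{2(1+r)}.$$
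The resulting bounds are $0.148,\ 0.194,\ 0.290$ for $q=1.08$, and $0.113,\ 0.160,\ 0.257$ for $q=1.1225$.

Two points remain for $A_3$. Let $s$ be the end and $s'$ the middle node. If the edge of $s'$ is non-plain, then $X_{s'}\ge0.384$ by Lemma 3.

First we improve $0.160$ to $0.164$. If $X_{s'}\ge0.384$, this follows from $X_s+X_{s'}\ge0.7113$. Otherwise the edge of $s'$ is plain with $\tanh\ell_{s'}<0.67$. Then $\cosh\ell_s>1.9$ by Lemma 1, and $X_s>0.48$.

Second, the edge of $s$ may be inner. Then $X_s\ge0.405$ by Lemma 3. If $\tanh\ell_s\ge0.9$, then (8) gives $X_s\ge0.438$. Otherwise Lemma 1 gives $X_{s'}\ge0.363$, and (5) gives $\mu\ge0.188$. ∎

## 7. Parasites

Let $C$ be a parasite, with $u$ and $r$ as in (P1) and (P2). The label $m=6$ is excluded because $\widetilde G_2$ is parabolic. The edges of $r$ and of all nodes of $C$ end on $u$. By (1),
$$t_u^2=\theta-\tfrac12+\tfrac14a(r,S)^2<\tfrac12,$$
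where $\theta$ is as follows.

| $C$ | $A_1$, $m=5$ | $H_2$ | $H_3$ | $A_1$, $m=7,8,9,10,\dots$ |
|---|---|---|---|---|
| $\theta$ | $\approx.1545$ | $\approx.2236$ | $\approx.4045$ | $\frac12\cos\frac{2\pi}m\approx.3117,\ .3536,\ .3830,\ .4045,\dots$ |

**Lemma 7.** *There is at most one parasite, except in the following cases, where there are two with a common host.*

- *The host is $B_2$, and both are $A_1$ with $m\ge7$.*
- *The host is $A_3$. One is $H_2$, attached to the middle node, and the other has $\theta\approx.4045$.*
- *The host is $D_4$. One is $A_1$ with $m=5$, and the other has $\theta\approx.4045$.*

*Proof.* A host is not itself a parasite. Distinct parasites have distinct facets $u,w$, and hence distinct nodes $r,r'$. Since $t_ut_w<1/2$, identity (1) forces $c(u,w)=0$ and $t_ut_w=W^S_{rr'}/4$. So they have the same host.

If $r,r'$ are the ends of $A_k$, this equation reads $1/\theta+1/\theta'=2k+2$. The first three values of $1/\theta$ are $2\sqrt5+2$, $2\sqrt5$ and $2\sqrt5-2$. The others are approximately $3.208,\ 2.828,\ 2.611,\dots$ and decrease to 2. No two of these values have an even integer sum.

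The remaining possibilities are $B_2$, the middle and an end of $A_3$, and two leaves of $D_4$. They give respectively
$$\theta\theta'=\tfrac18,\qquad\theta(\theta'-\tfrac18)=\tfrac1{16},\qquad\theta\theta'=\tfrac1{16}.$$
Comparison with the table leaves only the listed cases. No three parasites satisfy these equations pairwise. ∎

A *block* is a host together with its parasites, or any other single component.

**Proposition 8.** *Suppose no facet is exceptional. Then every block $U$ has $\mu(U)\ge\varepsilon|U|$. If $U$ contains a large component, then $\mu(U)\ge0.0545|U|+0.128$.*

*Proof.* By (3), we may discard any case in which $\mu(U)\ge1$. Single components are covered by (10) and Propositions 5 and 6. So let $U$ have a host $D$ of rank $k$.

Two kinds of parasite contribute on their own.

- A parasite $H_3$ has $\mu\ge1/16$. Indeed, the edge of its middle node has $\gamma a=\eta$ and $b^2\ge2$, and it is not a tip edge.
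- A parasite $A_1$ with $m\ge7$ has $\mu\ge0.028$ if $k\ge2$, by (6) and $\Phi(0.9)>0.028$.

So the host needs to account for only two nodes of a parasite $H_3$.

The parasites $H_3$, $H_2$, and $A_1$ with $m=5$ force a long edge in the host. Put $d=0,1,2$ respectively, and suppose that $r$ starts an unbranched path of $d$ bonds in $D$. The edge of the last node of this path ends on $u$, with $K=H_4$. By (9),
$$\beta\ge1.618,\ 1.538,\ 1.511\quad\text{respectively}.\tag{11}$$

**Hosts with $k\ge5$.** There is one parasite, and $r=s_1$. Apply Proposition 5 with the long edge (11). If $m\ge7$, add $0.028$ to $e_0$ instead. Let $j=1$ for a parasite $A_1$, and $j=2$ otherwise. The table gives at least $(k+j)/16$ for $A_5,A_6,A_7$. For large hosts it gives at least $\min\{1,\ 0.0545(k+j)+0.128\}$.

Now let $k\le4$. We postpone the last two configurations of Lemma 7 to cases (i) and (ii) below.

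**Parasite $H_3$.** By (11), $X_r^2\ge0.236,\ 0.302,\ 0.329$ for $k=1,2,3$, and $X_r^2\ge0.39$ for $B_4$ and $D_4$. For $A_4$ we have $X_r\ge0.608$. Lemmas 1 and 3 give $X\ge0.45$ at the neighbour of $r$, so $\mu(A_4)\ge0.379$ by (5). In every case $\mu(D)\ge(k+2)/16$.

**Parasite $H_2$.** Here $k\ge2$. If $r$ is a leaf, (11) gives $\mu(D)\ge0.279,\ 0.36,\ 0.40$ for $k=2,3,4$. Otherwise we are in case (i).

**Parasite $A_1$ with $m=5$.** If $k\le3$, then $C+u+D$ is a Lannér diagram. The edge of a leaf of $D$ farthest from $u$ is plain. It gives $0.236$ for $k=2$ and $0.298$ for $k=3$. For $A_4$ and $B_4$, (11) gives $0.40$. The host $D_4$ is case (ii).

**Parasites $A_1$ with $m\ge7$.** Suppose $a(r,S)^2=2$. Each parasite then has $\cosh\ell\ge1.274$. If $k\le3$, then $\rho\le1.041$ and it contributes more than $1/16$. If $k=4$, it contributes $0.06$ and the host contributes $0.267$.

Otherwise $r$ is an end of $A_k$. Its edge is plain with $\beta=1/(2\sin(\pi/m))$.

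- For $k=1$ we have $m\ge8$, so $X_r^2>0.13$.
- For $k=2$ the host and parasite give $0.141+0.049$.
- For $k=3$ and $m\ge8$ they give $0.23+0.028$.
- For $k=3$ and $m=7$ we have $X_r\ge0.413$. By Lemma 1 the middle node has $\cosh\ell\ge1.739$, hence $X\ge0.433$. By (5) the total is at least $0.227+0.028$.
- For $k=4$, add $0.028$ to the bound of Proposition 6.

**(i) $D=A_3$, with a parasite $H_2$ at the middle node.** The parasite contributes $f(1.3763,1.1225)^2>0.07$. The middle edge has $\cosh^2\ell=1+\eta$. Lemma 1 gives $\cosh\ell\ge2\eta a$ at both ends, so $X\ge0.42$ there by (8). Hence $\mu(D)\ge0.264$, and the total exceeds $5/16$.

If there is a second parasite, its node $r$ has a plain edge with $\beta=2\eta$, so $X_r\ge0.573$. Then $\mu(D)\ge0.38$, and $0.38+0.07>7/16$.

**(ii) $D=D_4$, with a parasite $A_1$ of label 5.** The edge of the branch node has $\cosh\ell=2\eta$. Lemma 1 gives $\cosh\ell\ge2\eta a$ at the other two leaves, so $X\ge0.52$ there by (8). Hence $\mu(D)\ge0.36>5/16$.

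If there is a second parasite, one of these leaves has $X\ge0.64$. Then $\mu(D)\ge0.46>7/16$. ∎

## 8. Proof of the theorem

Suppose $n\ge16$. We contradict (3).

**No facet is exceptional.** Sum Proposition 8 over the blocks. If there is no large component, the sum is at least $n/16\ge1$. Otherwise it is at least $0.0545\cdot16+0.128=1$.

**Some facet $u_0$ is exceptional.** Let $L_0$ be its Lannér diagram and put $t_0=t_{u_0}$. If $L_0=(2,3,7)$, then (6) shows that the two nodes of $L_0-u_0$ contribute at least $0.09$.

Let $w\notin S$ be any other facet. By (1), $w$ is joined to a node of $L_0$. So $t_0t_w\ge1/2$, or $t_0t_w\ge\frac12(\lambda_{u_0},\omega_s)$ for some $s\in L_0-u_0$.

If $L_0$ is dotted, or $L_0-u_0$ is the bond of label 7, this gives $t_0t_w\ge1/2$, while $t_0^2\le1/3$. If $L_0-u_0=A_2$, then $t_0t_w\ge0.3$ and $t_0^2<0.083$. If $L_0-u_0=2A_1$, then $t_0t_w\ge1/4$ and $t_0^2<0.062$. In all cases
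$$t_w^2\ge3/4.$$
In particular, no component outside $L_0$ is exceptional or a parasite.

If $\rho R\le A+Bb$ with $0\le A<1$, then (2), (4) and the Cauchy–Schwarz inequality give
$$X\ge\sqrt{1-A^2}-B/t_u.\tag{12}$$

Every edge of a component of rank at most 3 outside $L_0$ now has $X^2\ge0.135$. For plain edges this follows from (6), and for inner edges from (12). For tip edges use $\gamma^2a^2=t_u^2+b^{-2}\ge5/4$ in (7). Applying (5) to the two ends of $A_3$ gives $\mu(A_3)\ge0.202$.

Combine this with (10) and Propositions 5 and 6. Every component outside $L_0$ has $\mu(C)\ge|C|/16$. If there is no large component, every such component has $\mu(C)\ge|C|/15$. Three cases remain.

*There is no large component.* The sum in (3) is at least $15/15$ if $L_0$ is dotted, and at least $14/15+0.09$ otherwise.

*There is a large component of rank $k\le14$.* It contributes $e_0\ge(k+1)/16$. The sum is at least $16/16$ if $L_0$ is dotted, and at least $15/16+0.09$ otherwise.

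*There is a component $C$ of rank 15.* It contributes at least $0.981$. If $L_0=(2,3,7)$ or $t_0^2\ge0.1$, then $L_0-u_0$ contributes at least $0.023$, and the sum exceeds 1.

Otherwise $L_0$ is dotted and $t_w^2\ge2.5$ for all $w\ne u_0$ outside $S$. Since $R_1\le0.911$, inequalities (4) and (12) give $X_1\ge0.6$. In type $A$ this holds at both ends. Adding $y_1\ge0.6a_1$ to the constraints defining $e_0$ raises the minimum by at least $0.03$. At an end where those constraints fail, the proof of Proposition 5 gives $e\ge e_2>1$. Hence $\mu(C)>1$.

Every case contradicts (3), so $n\le15$. ∎
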